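# The norm-preserving extension sets of the polydisc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all relatively polynomially convex subsets of $\mathbb D^N$ from which bounded holomorphic functions extend without increase of norm. They are the holomorphic retracts and the graphs over one family of surfaces, attached to convex polygons. In particular, the Kosiński–Zwonek surface $\mathcal K\subset\mathbb D^3$ is an extension set although it is not a retract, while $\mathcal K\times\mathbb D$ is a Carathéodory set that is not an extension set.

## 1. Introduction

A set $V\subset\mathbb D^N$ has the *polynomial extension property* if every polynomial $p$ agrees on $V$ with some $F\in H^\infty(\mathbb D^N)$ of norm $\sup_V|p|$. A subvariety has the *extension property* if the same holds for every bounded holomorphic function on it. Retracts have both properties. The problem, going back to Rudin [Ru], is to decide which other sets do.

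As usual, we assume that $V$ is *relatively polynomially convex*: the polynomial hull of $\overline V$ meets $\mathbb D^N$ in $V$. Algebraic sets satisfy this.

### Previous results

- Retracts are the graphs over lower-dimensional polydiscs (Heath–Suffridge [HS]).
- In $\mathbb D^2$ every extension set is a retract (Agler–McCarthy [AM1]). The same holds for algebraic curves in $\mathbb D^N$ [KM1, Ma].
- Kosiński and Zwonek [KZ] showed that the non-retract
$$\mathcal K=\{z\in\mathbb D^3: z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1\}$$
is a *Carathéodory set*: its Carathéodory distance is that of $\mathbb D^3$. They left its extension property open.
- Kosiński and McCarthy [KM2] showed that, up to automorphism, $\mathcal K$ is the only algebraic Carathéodory set in $\mathbb D^3$ that is not a retract. They posed three problems. Does $\mathcal K$ have the extension property? Can the extensions be taken in the Schur–Agler class? Is there any Carathéodory set without the extension property?
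- Their preprint [KM3] introduces *Roman surfaces*, which generalize $\mathcal K$. It states that algebraic Carathéodory sets are the graphs over products of discs and Roman surfaces. It leaves the extension property of these surfaces open. We do not use that classification (see the final remark).

### New results

We identify $\mathbb D$ with the upper half-plane $\mathbb H$. For a nonzero $p=\alpha\times\beta$ with $\alpha,\beta\in\mathbb R^3$, define the *pencil*
$$\Phi_p(\zeta)=\frac{\beta\cdot\zeta}{\alpha\cdot\zeta},\qquad \zeta=[\zeta_0:\zeta_1:\zeta_2]\in\mathbb P^2 .$$
It is determined by $p$ up to an automorphism of $\mathbb H$. Let $\Gamma\subset\mathbb R^3$ be the cone over a convex polygon, with extreme rays $v_1,\dots,v_n$, $n\ge3$. Put
$$\Omega_\Gamma=\{\zeta:\Phi_{v_j}(\zeta)\in\mathbb H\text{ for all }j\},\qquad S_\Gamma=(\Phi_{v_1},\dots,\Phi_{v_n})(\Omega_\Gamma)\subset\mathbb H^n .$$
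We call $S_\Gamma$ a *polygon surface*. These are the Roman surfaces of [KM3] in projective coordinates, with redundant coordinates removed. The triangle gives $\mathcal K$.

**Theorem 1.** *For a nonempty relatively polynomially convex $V\subset\mathbb D^N$, the following are equivalent.*

1. *$V$ has the polynomial extension property.*
2. *$V$ is a submanifold, and every bounded holomorphic matrix-valued function on $V$ extends to $\mathbb D^N$ with the same norm.*
3. *$V$ is a retract or, after an automorphism of $\mathbb D^N$, the graph of a holomorphic map $S_\Gamma\to\mathbb D^{N-n}$.*

Thus extension sets that are not retracts exist, and they exist only in dimension two. No algebraicity is assumed.

**Theorem 2.** *Every holomorphic matrix function of norm at most $1$ on a polygon surface extends to the Schur–Agler class of $\mathbb D^n$. No polygon surface is a retract.*

**Theorem 3.** *$\mathcal K\times\mathbb D\subset\mathbb D^4$ is a Carathéodory set without the extension property.*

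Theorems 2 and 3 answer the question of [KZ] and all three problems of [KM2].

Several ideas are borrowed. Section 3 combines Agler's cone separation [Ag] with a matrix pencil of the kind used by Livšic [LKMV], in the spirit of [AM2]. The test function of Section 4 is the Agler–Young function of the symmetrized bidisc [AY] in other coordinates. Balanced discs come from [AM1, KM1].

**Conventions.** We pass freely between $\mathbb D$ and $\mathbb H$. Hulls and the polynomial extension property refer to $\mathbb D$, and "real" refers to $\mathbb H$. A *Pick function* is a holomorphic function with values in $\mathbb H$. A *disc* in $V$ is a holomorphic map $\mathbb D\to V$. Put $\theta_j=dz_j/(1-|z_j|^2)$, or $dz_j/(z_j-\bar z_j)$ on $\mathbb H$, and $\|X\|=\max_j|\theta_j(X)|$.

## 2. Polygon surfaces

For $p=\alpha\times\beta$ we have
$$\operatorname{Im}\big((\beta\cdot\zeta)\overline{(\alpha\cdot\zeta)}\big)=p\cdot(\operatorname{Re}\zeta\times\operatorname{Im}\zeta),\qquad(\alpha\cdot\zeta)^2d\Phi_p=p\cdot(\zeta\times d\zeta).\tag{1}$$
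A non-real point of $\mathbb P^2$ lies on exactly one real line. By (1), $\Omega_\Gamma$ is the disjoint union of one half of each real line $\{\ell\cdot\zeta=0\}$ with $\ell>0$ on $\Gamma\setminus0$. We call these halves the *lines of* $\Omega_\Gamma$. Each $\Phi_p$, $p\in\Gamma\setminus0$, maps each of them conformally onto $\mathbb H$. Hence $\Omega_\Gamma$ is contractible.

Two of the pencils, written with a common denominator, are affine coordinates on $\mathbb P^2$. So $S_\Gamma$ is an algebraic submanifold biholomorphic to $\Omega_\Gamma$.

Fix a non-real point and choose real coordinates in which it is $[0:1:i]$. For $p=(1,p_1,p_2)$ we have $\Phi_p=(\zeta_2-p_2\zeta_0)/(\zeta_1-p_1\zeta_0)$. In suitable linear coordinates on the tangent space, the hyperbolic length of $d\Phi_p(X)$ is therefore
$$|X_0+\hat pX_1|,\qquad \hat p=p_1+ip_2,\tag{2}$$
and $X_1=0$ is the direction of the real line. To compute the maximum of (2) over finitely many $p$, exactly the vertices of their convex hull are needed. So no two coordinates determine the norm on $S_\Gamma$. By [HS] and Schwarz's lemma, $S_\Gamma$ is not a retract.

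For a triangle, take $v_1=e_2$, $v_2=-e_1$, $v_3=e_0$ and $\zeta=[1:x:y]$. The surface is $\{(x,y,y/x)\}\cap\mathbb H^3$. Replacing $y$ by $-1/y$ turns it into $\{z_1z_2z_3=-1\}$. We call any image of it under coordinatewise automorphisms a *copy of $\mathcal K$*; this is justified by (K3) below.

Call a point of a surface in $\mathbb H^3$ *triangular* if, in the relation $\sum c_j\theta_j=0$ on its tangent plane, the $|c_j|$ are the sides of a nondegenerate triangle. Exactly two tangent directions then satisfy $|\theta_1|=|\theta_2|=|\theta_3|$. We call these directions *balanced*. A disc is *balanced* if its three components are automorphisms.

**(K1)** On $z_1z_2z_3=-1$ we have $\sum\arg z_j=\pi$, and $|c_j|$ is proportional to $\sin\arg z_j$. So every point is triangular, and the angle opposite the side $|c_j|$ is $\arg z_j$.

**(K2)** Both $[1:x:y]$ and $[1:1/x:1/y]$ present this surface as a polygon surface. The two lines through a point are different. So every balanced disc in it is a line in one of these two models.

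**(K3)** *An irreducible real surface in $(\mathbb P^1)^3$ that has degree one in each variable and has a triangular point meets $\mathbb H^3$ in a copy of $\mathcal K$.* This is essentially due to Maciaszek; see [KM2].

Indeed, in disc coordinates centred at a generic triangular point, reality forces the equation
$$a_1z_1+a_2z_2+a_3z_3=\bar a_1z_2z_3+\bar a_2z_1z_3+\bar a_3z_1z_2 .$$
Rotations make the $a_j$ positive. So the surface is determined by the shape of the triangle, and by (K1) every shape occurs on $z_1z_2z_3=-1$.

## 3. Proof of Theorem 2

Choose real coordinates $\zeta=[1:s:t]$ with $v_1=e_2$, so that $\Phi_{v_1}=s$. Let $f:\Omega_\Gamma\to M_r$ be holomorphic with $\|f\|\le1$.

**Lemma 4.** *Let $S,T$ be simultaneously diagonalizable operators on a finite-dimensional Hilbert space $\mathcal E$, with joint eigenvalues in $\Omega_\Gamma$. If $\operatorname{Im}\Phi_{v_j}(S,T)>0$ for all $j$, then $\|f(S,T)\|\le1$.*

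*Proof.* Put $Z=(I,S,T)$ and
$$\sigma(p)=p_0\operatorname{Im}(S^*T)-p_1\operatorname{Im}T+p_2\operatorname{Im}S,\qquad p\in\mathbb C^3.$$
For real $\alpha,\beta$ we have $\sigma(\alpha\times\beta)=\operatorname{Im}((\alpha\cdot Z)^*(\beta\cdot Z))$. Hence $\sigma>0$ on $\Gamma\setminus0$. Direct expansion shows that $Sx=sx$ and $Tx=tx$ imply $\sigma(1,s,t)x=0$.

Put
$$[x,y]=\langle(\operatorname{Im}S)x,y\rangle,\qquad A(s)=-(\operatorname{Im}S)^{-1}\sigma(1,s,0).$$
For real $s$, the operator $A(s)$ is self-adjoint for the inner product $[\cdot,\cdot]$. Also, $A(s)x=tx$ is equivalent to $\sigma(1,s,t)x=0$.

Suppose this holds with $x\ne0$ and $s\in\mathbb H$. Put $\zeta=(1,s,t)$ and define $\ell\in\mathbb R^3$ by $\ell\cdot p=\langle\sigma(p)x,x\rangle$. Then $\ell>0$ on $\Gamma\setminus0$ and $\ell\cdot\zeta=0$. So $\operatorname{Re}\zeta\times\operatorname{Im}\zeta=c\ell$, and pairing with $e_2$ gives $c>0$. By (1), $\zeta\in\Omega_\Gamma$.

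The functional calculus therefore defines a holomorphic function $\Psi(s)=f(s,A(s))$ on $\mathbb H$, acting on $\mathbb C^r\otimes\mathcal E$. By Rellich's theorem [Ka, II.6.1], near a real point $s_0$ we have $A(s)=\sum t_l(s)P_l(s)$, where the eigenvalues $t_l$ and eigenprojections $P_l$ are holomorphic and the $P_l(s_0)$ are orthogonal. Thus
$$\Psi(s)=\sum f(s,t_l(s))\otimes P_l(s)$$
has $[\cdot,\cdot]$-norm at most $1+o(1)$ as $s\to s_0$. At $\infty$, apply the same argument to $A(s)/s$. By the maximum principle, $\Psi$ is contractive on $\mathbb H$.

Write $y\in\mathbb C^r\otimes\mathcal E$ as $\sum y_a$ according to the joint eigenvalues $(s_a,t_a)$. Then $f(S,T)y_a=\Psi(s_a)y_a$ and $[y_a,y_b]=\frac{s_a-\bar s_b}{2i}\langle y_a,y_b\rangle$. Hence
$$\|y\|^2-\|f(S,T)y\|^2=\sum_{a,b}\frac{2i}{s_a-\bar s_b}\Big([y_a,y_b]-[\Psi(s_a)y_a,\Psi(s_b)y_b]\Big).$$
This is nonnegative by Pick's inequality for $\Psi$. ∎

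Now work in $\mathbb D^n$, and let $\Lambda\subset S_\Gamma$ be finite. Consider the kernels $\sum_j(1-z_j\bar w_j)G_j(z,w)$ on $\Lambda$, with $G_j$ positive semidefinite and $M_r$-valued. They form a closed convex cone containing all positive kernels.

Suppose $I-f(w)^*f(z)$ is not in this cone. Choose a linear functional $L$ that is negative on it and nonnegative on the cone, and add to $L$ a small positive multiple of the trace. Then $\|g\|^2=L(g(w)^*g(z))$ is a Hilbert norm on the row-valued functions on $\Lambda$. Multiplication by each $z_j$ is a strict contraction for this norm. Lemma 4, applied to the column of the $r$ constant basis rows, gives $L(I-f(w)^*f(z))\ge0$, a contradiction.

So $f|_\Lambda$ has an Agler decomposition. By the realization theorem [Ag], it extends to a Schur–Agler function on $\mathbb D^n$. Let $\Lambda$ increase to a dense set and apply Montel's theorem. ∎

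In particular, commuting strict contractions satisfying the equation of $\mathcal K$ obey $\|p(T)\|\le\sup_{\mathcal K}\|p\|$ for every matrix polynomial $p$. Indeed, an extension differs from $p$ by a multiple of that equation.

## 4. The obstruction

**Lemma 5.** *Let $b=P/Q$ be a real rational Pick function of degree $n$, in lowest terms. Let $b_\epsilon$ be Pick functions on $\mathbb H$ such that $(b_\epsilon-b)/\epsilon\to G$ uniformly near some point of $\mathbb H$ as $\epsilon\downarrow0$.*

(a) *If $Q^2G$ is a polynomial of degree at most $2n$, then $\operatorname{Im}(Q^2G)\ge0$ on $\mathbb R$.*

(b) *If the limit is two-sided, then $Q^2G$ is a real polynomial of degree at most $2n$.*

*Proof.* Pass to the disc, with the given point at $0$. Write $b=\tilde q/q$, where $q$ has no zeros in $\overline{\mathbb D}$ and $\tilde q=\lambda^n\bar q$ on $\mathbb T$. For a nonzero trigonometric polynomial $w\ge0$, put
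$$L_w(g)=\operatorname{Re}\int_{\mathbb T}g\,\bar b\,|q|^2w=\operatorname{Re}\int_{\mathbb T}g\,q^2\lambda^{-n}w .$$
This depends only on finitely many Taylor coefficients of $g$ at $0$. On the unit ball of $H^\infty$ it is maximized exactly at $b$. So $L_w(G)\le0$.

In case (a), this gives $\operatorname{Re}(\lambda^{-n}q^2G)\le0$ on $\mathbb T$. In case (b), every $L_w(G)$ vanishes, so the Laurent coefficients of $\lambda^{-n}q^2G$ satisfy $a_{-j}=-\bar a_j$. In half-plane variables, $\lambda^{-n}q^2G$ becomes a positive multiple of $iQ^2G/(1+\lambda^2)^n$. Both claims follow. ∎

**Lemma 6.** *Let $F$ be a Pick function on $\mathbb H^N$, and let $\varphi$ be a disc with $F\circ\varphi=b$ as above. Put $h_k=(\partial_kF)\circ\varphi$.*

(a) *For $a=0,1,2$, the function $Q^2h_k\varphi_k^a$ is a real polynomial of degree at most $2n$. Moreover, $Q^2h_k\ge0$ on $\mathbb R$.*

(b) *If $h_k\equiv0$ for all $k\in J$, then $F(z)=b(\lambda)$ whenever $z_j=\varphi_j(\lambda)$ for all $j\notin J$.*

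*Proof.* For (a), replace $\varphi_k$ in turn by $\varphi_k+\epsilon$, $e^\epsilon\varphi_k$, $\varphi_k/(1-\epsilon\varphi_k)$ and $\varphi_k+i\epsilon$, and apply Lemma 5.

For (b), let $c\in(0,\infty)^J$. The function $t\mapsto L_1(b)-L_1(F(\varphi+tc))$, with $L_1$ computed after passing to the disc, is harmonic near $\mathbb H\cup\{0\}$. It is nonnegative on $\mathbb H$ and vanishes to second order at $0$. By Hopf's lemma it is zero. So $F(\varphi+tc)=b$, and the identity theorem finishes the proof. ∎

Take $\mathcal K=\{(x,y,y/x)\}\cap\mathbb H^3$, with $v_1,v_2,v_3$ and $\Omega=\Omega_\Gamma$ as in Section 2. Our test function is
$$f(\zeta,\omega)=\frac PQ=\frac{x+y+\omega(1+2x-2y)}{1-\omega(x+y)}.\tag{3}$$
Here $\alpha=(1,-\omega,-\omega)$ and $\beta=(\omega,1+2\omega,1-2\omega)$, so
$$p(\omega):=\alpha\times\beta=(1+\omega)^2v_1+(1-\omega)^2v_2+4\omega^2v_3.\tag{4}$$
For $\zeta\in\Omega$ and real $\omega$, (1) gives $\operatorname{Im}f>0$. The only possible pole in $\omega$ is $1/(x+y)$, which lies in the lower half-plane. So $f$ is a Pick function on $\mathcal K\times\mathbb H$.

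**Proposition 7.** *The function $f$ has no Pick extension to $\mathbb H^4$.*

*Proof.* Suppose $F$ is one. By the theorems of Fatou and Montel, for almost every real $\omega$ the boundary function $F_\omega$ exists and is a Pick extension of $f_\omega=\Phi_{p(\omega)}$ to $\mathbb H^3$.

Let $Q_1,Q_2,Q_3=1,1,x$ be the denominators of the three coordinates. Lemma 6(a) with $n=1$ shows that $R_k=Q^2Q_k^{-2}\partial_kF_\omega$ is a real constant on each line of $\Omega$. Being holomorphic and real, $R_k$ is constant on $\Omega$. The chain rule and (1) give $p(\omega)=\sum R_kv_k$. So $R_3=4\omega^2$.

Each line of $\Omega$ has one point where $y/x=i$. Restrict $F_\omega(x,y,i)$ and $f_\omega$ to the line. At that point they have the same value, and their derivatives differ by $O(\omega^2)$. The second function is a conformal map onto $\mathbb H$. If $g:\mathbb D\to\mathbb D$ has $g(0)=0$ and $g'(0)=1+O(\omega^2)$, then the Schwarz–Pick lemma for $g(\lambda)/\lambda$ gives $g(\lambda)=\lambda+O(\omega^2)$ locally uniformly. Hence
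$$F(x,y,i,\omega)-f(x,y,\omega)=O(\omega^2)$$
for almost every small real $\omega$, locally uniformly on $\Omega$.

After a Cayley transform of the values, this difference is a bounded holomorphic function of $\omega\in\mathbb H$. Since $\omega^2/(\omega+i)^2$ is outer, the estimate also holds for small $\omega\in\mathbb H$. Thus, on $\Omega$,
$$F(x,y,i,i\epsilon)=x+y+i\epsilon\,q(x,y)+O(\epsilon^2),\qquad q=(x+y)^2+2(x-y)+1 .$$
The disc $(x,y)=(\lambda,-1/\lambda)$ lies in $\mathbb H^2$ and meets $\Omega$. Lemma 5(a) gives $\lambda^2q(\lambda,-1/\lambda)\ge0$ on $\mathbb R$. At $\lambda=-1$ the value is $-3$, a contradiction. ∎

By [KZ], the Lempert function of $\mathcal K$ equals the Carathéodory distance of $\mathbb D^3$. Taking products of discs shows that $\mathcal K\times\mathbb D$ is a Carathéodory set. This proves Theorem 3.

**Lemma 8.** *In disc coordinates, $f$ is a pointwise limit on $\mathcal K\times\mathbb D$ of polynomials bounded there by $1$.*

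*Proof.* A point of the Zariski closure of $\mathcal K$ is a triple of concurrent lines through the three non-collinear vertices. So $\zeta$ extends holomorphically to this closure.

Let $z$ lie in the polynomial hull $\widehat{\mathcal K}$. If $z\in\mathbb T^3$, then $z\in\overline{\mathcal K}$. Otherwise $\zeta(z)$ is a vertex, or is non-real with $\operatorname{Re}\zeta\times\operatorname{Im}\zeta\ge0$ on $\Gamma$. In every case $\zeta(z)\in\overline\Omega$.

For $\zeta\in\overline\Omega$, Hurwitz's theorem shows that $P+iQ$ either has no zero $\omega\in\mathbb H$ or vanishes identically. The latter happens only at $x=y=-i/2$, which is not in $\overline\Omega$. So in disc coordinates, $f(\zeta,r\omega)$ is holomorphic on the variety near $\widehat{\mathcal K}\times\overline{\mathbb D}$ for each $r<1$. Apply the Oka–Weil theorem. ∎

## 5. Discs in an extension set

In Theorem 1, the implication 3 ⇒ 2 follows from Theorem 2, and 2 ⇒ 1 is trivial. **From now on $V$ satisfies condition 1.**

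The hypotheses are invariant under automorphisms of $\mathbb D^N$. If $w\in\mathbb D^N\setminus V$, choose $p$ with $|p(w)|>\sup_V|p|$ and a norm-preserving extension $F$. Then $F-p$ vanishes on $V$ but not at $w$. So $V$ is an analytic set. Let $T_zV$ denote its Zariski tangent space.

For a unit vector $X$, call $z_j$ *active* if $|\theta_j(X)|=1$. Call $X\in T_zV$ *rigid* if the active $dz_j$ span $T_z^*V$.

**Lemma 9.** *Let $0\in V$ and $\|X\|_\infty=1$. Suppose that $X\in T_0V$, or that $tX\in V$ for some $t\in(0,1)$. Let $S=\{j:|X_j|=1\}$, and suppose the $dz_j$, $j\in S$, span $T_0^*V$. Then there is a disc $\varphi$ in $V$ with $\varphi(0)=0$ and $\varphi_j(\lambda)=\lambda X_j$ for $j\in S$, such that $\varphi'(0)=X$ or $\varphi(t)=tX$, respectively.*

*Proof.* Rotate so that $X_j=1$ for $j\in S$. Let $u$ be one of these coordinates, and put $Y=\{z\in V:z_j=u\text{ for }j\in S\}$. In the first case put $t=0$ and $L(p)=dp_0(X)$. In the second put
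$$L(p)=\big(p(tX)-(1-t^2)p(0)\big)/t .$$
In both cases $L(F)$ is the Poisson integral at $t$ of $\bar\lambda F(\lambda X)$. The extension property gives $|L(p)|\le\sup_V|p|$. So $L$ is represented by a measure $\mu$ on $\overline V$ of norm at most $1$.

Since $L(z_j)=1$ for $j\in S$, the measure $\nu=u\mu$ is a probability measure on
$$A=\overline V\cap\{|u|=1,\ z_j=u\text{ for }j\in S\}.$$
Moreover,
$$\int p\,d\nu=p(tX),\qquad\int p\,|1-tu|^2d\nu=(1-t^2)p(0).$$
So $0$ and $tX$ lie in $\widehat A\setminus A$. By Oka–Weil they are not isolated in $\widehat A$. Since $\widehat A\cap\mathbb D^N\subset Y$, they are not isolated in $Y$.

By the spanning hypothesis, $Y$ is near $0$ a smooth curve parametrized by $u$. In the first case this curve is tangent to $X$. Let $G$ be the irreducible component of $Y$ through $0$, and let $C$ be a component through $tX$. We must show that $C=G$ and that $u:G\to\mathbb D$ is an isomorphism.

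We use downward induction on $|S|$. Put $\chi(z)=\max_{k\notin S}|z_k|$, with $\chi=0$ if $S$ contains all indices. Suppose $w\in Y\setminus0$ has $\chi(w)=|u(w)|$. The induction hypothesis applies to $w$, and shows that $w\in G$ and that $u:G\to\mathbb D$ is an isomorphism.

So if our claim fails, then $\chi\ne|u|$ on the complement in $C$ of a proper analytic subset, namely $C\cap G$ or $\{0\}$. This complement is connected and contains points with $\chi<|u|$. Hence $\chi\le|u|$ on $C$. Then $u:C\to\mathbb D$ is proper, so it is a finite branched covering, and its fibre over $0$ is $\{0\}$. Thus $C=G$ and the degree is one, a contradiction. ∎

By the maximum principle, a polynomial on $T_zV\neq0$ attains its maximum modulus over the unit ball at a rigid vector. Hence:

**(R)** No nonzero polynomial on $T_zV$ vanishes at all rigid vectors.

**Lemma 10.**

(a) *Every rigid vector is tangent to a disc in $V$ whose active coordinates are automorphisms.*

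(b) *$V$ is a connected submanifold, of dimension $d$ say.*

(c) *If $d$ coordinates determine the norm on some $T_zV$, then $V$ is a retract. This always holds if $d\le1$.*

*Proof.* Part (a) is Lemma 9.

(b) Near $z$, the set $V$ lies in a manifold with tangent space $T_zV$. If a function on that manifold vanishes on $V$, its lowest homogeneous part vanishes at all rigid vectors, by (a). By (R) the function is zero. So $V$ is smooth.

Suppose $0\in V$ lies outside a component $V_0$. Choose a holomorphic $g\not\equiv0$ on $V_0$ that vanishes wherever some coordinate projection has less than its generic rank. For $r$ close to $1$, maximize $|g|e^{|z|^2}$ on $V_0\cap r\overline{\mathbb D}^N$. At the maximum point $z$, fix the coordinates of largest modulus. The resulting fibre is locally a manifold on which a strictly plurisubharmonic function has a maximum, so it is a point. The differentials of these coordinates therefore span $T_z^*V$. Lemma 9, based at $z$, joins $z$ to $0$ in $V$, a contradiction.

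(c) Take the point to be $0$, and write $V$ locally as the graph of a map $g$ of those $d$ coordinates. By (a), $g(\lambda X)$ extends to a map $\mathbb D\to\mathbb D^{N-d}$ for each $X\in\mathbb T^d$. The homogeneous parts of $g$ are thus bounded by $1$ on $\mathbb T^d$, and $g$ extends to a map $\mathbb D^d\to\mathbb D^{N-d}$. Its graph is $V$, by (b). ∎

Henceforth **$V$ is not a retract**, so $d\ge2$. If one coordinate is an automorphism of another on $V$, deleting it affects neither the hypotheses nor the conclusion. We assume there are no such *duplicates*.

## 6. Fibred surfaces

**Lemma 11.** *Let $U\subset\mathbb H^3$ be a small connected piece of a smooth surface with all points triangular. Choose a balanced direction continuously on $U$. Suppose that for each $z\in U$, the balanced disc in that direction lies in $U$ near $z$. Then $U$ lies in a copy of $\mathcal K$.*

*Proof.* The disc is
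$$\varphi_j(\lambda)=\frac{z_j-w_jX_j\lambda}{1-X_j\lambda},\tag{5}$$
where $w=\bar z$ and $X=X(z,\bar z)$ is real-analytic. Let $U^*$ be the complex conjugate of $U$. By polarization, (5) lies in $U$ for small $\lambda$ also when $(z,w)\in U\times U^*$ is near the set $w=\bar z$ and $X=X(z,w)$.

Fix $z$. The pairs $(w,X)$ for which (5) lies in $U$ near $\lambda=0$ form an algebraic set, because the Taylor coefficients of a defining function of $U$ along (5) are polynomials in $(w,X)$. Take an irreducible component containing all the pairs $(w,X(z,w))$. Let $\mathcal X\subset(\mathbb P^1)^3$ be the Zariski closure of the union of its curves.

These curves lie in $U$ for small $\lambda$, and they cover an open part of $U^*$ at $\lambda=\infty$. So $\mathcal X$ is an irreducible surface containing both $U$ and $U^*$. In particular it is real.

Now choose $z$ to be a smooth point of $\mathcal X$, and resolve the singularities of $\mathcal X$. The curves (5) give uncountably many smooth rational curves through one point. Two of them are homologous, so one of them, $C$, has $C^2\ge1$. After blowing up points of $C$ we may assume $C^2=1$.

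A smooth rational curve of self-intersection $1$ on a smooth projective surface is the pullback of a line under a birational morphism to $\mathbb P^2$ (see [BHPV, V.4.3]). Each $z_j$ has degree one on $C$, so it becomes a quotient of linear forms. Any two of the $z_j$ are independent, and hence they generate the function field. So $\mathcal X$ has degree one in each variable. Apply (K3). ∎

Let $I$ be a set of $d-1$ coordinates, and let $m_i$, $i\in I$, be automorphisms. Let $M$ be an irreducible component of
$$\{z\in V: z_i=m_i(u)\ (i\in I)\text{ for some }u\in\mathbb D\}$$
that contains a point where the $dz_i|_V$ are independent. Then $M$ is a surface with a map $u:M\to\mathbb D$. A *section* is a disc $\varphi$ in $M$ with $u\circ\varphi=\mathrm{id}$.

Let $M^\circ$ be the set where the $dz_i|_V$ are independent and where every $dz_k\wedge dz_l|_M$ that is not identically zero is nonzero. It is the complement of a proper analytic subset of $M$, so it is connected. For $z\in M^\circ$ put
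$$B_z=\{X\in T_zM:\theta_u(X)=1,\ \|X\|\le1\}.$$
This is a compact convex subset of a complex line. Its boundary points are rigid, so they are tangent to sections. *Assume that some $B_z$ has more than one point.*

If $dz_k\wedge du\equiv0$ on $M$, one section $\varphi$ shows that $z_k=\varphi_k(u)$ on $M$. Such a coordinate imposes no constraint on any $B_z$. Call the other coordinates *vertical*. Each vertical coordinate confines $B_z$ to a round disc.

We identify coordinates that differ on $M$ by an automorphism. Two different vertical coordinates active at the same $X\in B_z$ then have different circles. Otherwise their differentials would be proportional at $z$, hence everywhere. One would be locally a function of the other, and the section tangent to $X$ would make this function an automorphism.

Let $\kappa_l(z)$ be the angular measure of the part of the $l$-th circle lying in $B_z$, and let $\kappa=\sum_l\kappa_l$. Different circles meet in finite sets, so each $\kappa_l$ is continuous on $M^\circ$. Also, $\kappa(z)>0$ exactly when $B_z$ has more than one point. Call $z_l$ a *side* at $z$ if $\kappa_l(z)>0$.

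**Lemma 12.**

(a) *For $z$ in a dense open set, every corner of $B_z$ persists at nearby points, and its two sides $z_k,z_l$ have the property that $(u,z_k,z_l)$ maps $M$ into a copy of $\mathcal K$.*

(b) *The function $\kappa$ is locally constant on the fibres of $u$ in $M^\circ$, and it is everywhere positive.*

(c) *Any two sides, at any points, are Möbius functions of each other with coefficients in $\mathbb R[u]$.*

*Proof.* (a) At a corner, two circles cross transversally. This says that $(u,z_k,z_l)$ is triangular. For each pair of circles and each local branch of their crossing, the set of $z$ at which the crossing lies in $B_z$ is closed. Off the boundaries of these sets, corners persist, and Lemmas 10(a) and 11 apply.

(b) Write the relation as $c_u\theta_u+c_k\theta_k+c_l\theta_l=0$. The exterior angle at the corner is the angle between $c_k\theta_k$ and $-c_l\theta_l$, which is the angle of the triangle opposite $|c_u|$. By (K1), it is a continuous function of $u$ alone, determined by the pair $k,l$.

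If $\kappa(z)>0$, then $\kappa(z)$ is $2\pi$ minus the sum of the exterior angles. So $\kappa(z)$ lies in a finite set determined by $u(z)$. This holds on a dense set, and hence everywhere by continuity. Thus $\kappa$ is locally constant on fibres.

For positivity it suffices to show that $\{\kappa>0\}$ is closed in $M^\circ$. Let $z^*$ be a limit point and take $z$ near it with $\kappa(z)>0$. Choose $X\in\partial B_z$ with only one active vertical coordinate $z_l$. The section tangent to $X$ has $z_l=m_0(u)$ for an automorphism $m_0$.

By Lemma 10(a), each automorphism $m$ near $m_0$ gives a section $\varphi_m$ with $z_l=m(u)$, depending continuously on $m$. By Schwarz's lemma, $z'=\varphi_{m_0}(u(z^*))$ is close to $z^*$. Since $(u,z_l)$ are local coordinates there, a one-parameter family of the $\varphi_m$ passes through $z'$, with different tangents. Hence $\kappa(z^*)=\kappa(z')>0$.

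(c) At a generic point this follows from (a) by going around $\partial B_z$. Sides persist at nearby points, every point has a side, and $M^\circ$ is connected. ∎

## 7. Dimension two

Let $d=2$. We apply Section 6 with $M=V$ and $u=z_i$, and write $V^\circ$ for $M^\circ$. Call $z_i$ *essential* at $z\in V^\circ$ if its cell
$$\{[X]:\|X\|=|\theta_i(X)|\}\subset\mathbb P(T_zV)$$
has interior. This cell is $B_z$. By Lemma 12(b), the set $E$ of essential coordinates does not depend on $z$. Thus $\|X\|=\max_{i\in E}|\theta_i(X)|$ on all of $V$.

Since there are no duplicates, every member of $E$ is needed in this maximum on $V^\circ$. Consequently any three members are triangular there. By Lemma 10(c), $|E|\ge3$ and every cell has a corner.

The sides of a cell are the neighbouring essential coordinates, and the adjacency graph is connected. By Lemma 12(c), all adjacent pairs generate the same field over $\mathbb R$. Let $\pi:V\to\mathbb C^2$ be given by one such pair. Then $z_k=r_k\circ\pi$ for $k\in E$, with $r_k$ real rational.

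Let $Z$ be an algebraic curve containing the poles of the $r_k$ and the zeros of the forms $dr_k\wedge dr_l$, $k\ne l$. Since $V$ is complete for $\|\cdot\|$, paths lift, and $\pi(V)\setminus Z$ is a full component $U$ of $\{\operatorname{Im}r_k>0,\ k\in E\}\setminus Z$.

Let $E_0$ be the set of $i\in E$ such that, at some point of $\partial U\setminus Z$, only $r_i$ is real. Off $Z$, the points where two of the $r_k$ are real form a set of real codimension two, which disconnects nothing. Together with the open mapping theorem, this shows that
$$U\text{ is a component of }\{\operatorname{Im}r_k>0,\ k\in E_0\}\setminus Z.\tag{6}$$

**Claim.** *If $i\in E_0$ and $k\in E\setminus\{i\}$, then $(r_i,r_k)$ is birational.*

Let $l$ be adjacent to $i$, and use the birational coordinates $(u,s)=(r_i,r_l)$. Near a boundary point at which only $u$ is real,
$$\theta_k=c\,\theta_l+O(\operatorname{Im}u)\,\theta_i,\qquad |c|=\frac{|\partial_sr_k|\operatorname{Im}s}{\operatorname{Im}r_k}.$$
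The triangle inequalities force $|c|=1$ for real $u$. So $r_k(u,\cdot)$ is a local hyperbolic isometry, hence a Möbius map, for an interval of real $u$. This proves the claim.

If $|E_0|\le2$, then $E_0$ lies in a birational pair $\{i,j\}\subset E$. By (6) and Riemann's extension theorem, every $r_k$ is then a Pick function of $(r_i,r_j)$. By Schwarz's lemma this contradicts $|E|\ge3$. So $|E_0|\ge3$.

Take $1,2\in E_0$ and use $(z_1,z_2)\in\mathbb P^1\times\mathbb P^1$ as coordinates. By the claim and (K3), for each other $k\in E$ the triple $(z_1,z_2,z_k)$ lies in a copy of $\mathcal K$. So the level curves of $z_k$ are the $(1,1)$-curves through a pair $A_k$ of real points not on a common ruling.

The degree of $(z_k,z_l)$ is $2-|A_k\cap A_l|$. So $|A_k\cap A_l|=1$ whenever $k\in E_0$ and $l\ne k$. There are two cases:

- The pairs $A_k$, $k\in E_0\setminus\{1,2\}$, have a common point.
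- They are the three pairs in a three-point set. No further pair meets each of them exactly once, so $E=E_0$ and $|E|=5$.

Blowing up a real point $a$ and contracting the two rulings through it gives $\mathbb P^2$. The $(1,1)$-curves through $a$ become lines. The functions $z_1,z_2$, and all $z_k$ with $a\in A_k$, become pencils $\Phi_{p_k}$.

Suppose the second case occurs for every choice of $1,2$. Label $E$ so that $z_1,z_2,z_3$ are active at a corner. The disc tangent to that corner is half of a real $(1,1)$-curve on which $z_3$ has degree one. So this curve passes through a point $a\in A_3$, say $a\in A_3\cap A_4$.

In the resulting $\mathbb P^2$ the curve is a real line, which we place at infinity. By (2), the points $p_1,\dots,p_4$ are the vertices of a convex quadrilateral. The level curves of $z_5$ are the conics through these vertices. One of them is a real ellipse, which meets the line at infinity in two conjugate non-real points. So $z_5$ takes a value in $\mathbb R\cup\{\infty\}$ on the disc, which is impossible.

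We may therefore assume the first case. Then $z_k=\Phi_{p_k}$ for $k\in E_0$. By (1) and (2), these $p_k$ are the extreme rays of the cone $\Gamma$ over a polygon. By (6), every $r_k$, $k\in E$, is a Pick function on $\Omega_\Gamma$. Theorem 2 and Schwarz's lemma give $E=E_0$.

So the projection $V\to S_\Gamma$ is a local isometry. It is a covering because $V$ is complete, and it is an isomorphism because $S_\Gamma$ is contractible. Thus $V$ is a graph over $S_\Gamma$. ∎

## 8. Dimension at least three

Let $d\ge3$. We will contradict Proposition 7.

A *linear curve* in a product of projective spaces is a curve $\lambda\mapsto a+\lambda b$ in homogeneous coordinates, with $a,b$ real.

**Lemma 13.** *Let $g$ be holomorphic and multihomogeneous on a connected open set of homogeneous coordinates. Consider a non-meagre set of linear curves with $a+ib$ in that set.*

(a) *If $g(a+\lambda b)$ is always a polynomial of degree at most $n$, then $g$ is a polynomial.*

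(b) *If $g$ has multidegree zero and $g(a+\lambda b)$ is always a Möbius map, then $g$ is a quotient of linear forms on one factor.*

*Proof.* Each hypothesis gives a differential identity that is holomorphic in $x=a+ib$ and polynomial in $b=(x-\bar x)/2i$. By real-analyticity and polarization, it holds for independent complex $x$ and $b$. In (a), it says that all derivatives of order $n+1$ vanish.

In (b), the Schwarzian derivative vanishes on every line. Expand $g=g_0+g_1+g_2+\cdots$ at a point where $g_1\ne0$. Then $g_1g_3=g_2^2$, so $g_1$ divides $g_2$, and $g=g_0+g_1/(1-g_2/g_1)$. Thus $g$ is a quotient of affine functions. Invariance under separate scalings of the factors gives the claim. ∎

Let $\pi$ be a holomorphic map from $V$ to such a product of dimension $d$. A linear curve $c$ *lifts* if the germ of $\sigma\circ c$ at some $\lambda_0\in\mathbb H$ extends to a disc in $V$, where $\sigma$ is a local inverse of $\pi$. Countably many pairs $(\sigma,\lambda_0)$ suffice. For a fixed pair, lifting is a relatively closed condition, by Montel's theorem. Baire's theorem therefore gives:

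**(B)** Suppose that, for a non-meagre set of values of some of the parameters, the curves lift for a nonempty open set of values of the remaining parameters. Then a nonempty open set of curves lifts through a single pair $(\sigma,\lambda_0)$.

A *wall* consists of:

- a holomorphic map $\zeta:V\to\mathbb P^2$ such that three coordinates of $V$ are pencils $\Phi_p\circ\zeta$ with independent vectors $p$;
- coordinates $\omega_1,\dots,\omega_{d-2}$;
- a nonempty open set of linear curves that lift, through a single pair, for $\pi=(\zeta,\omega_1,\dots,\omega_{d-2})$.

### Step 1. A wall exists

Choose $z\in V$ at which every wedge product of the $dz_j$ that is not identically zero is nonzero. Suppose the active coordinates of a rigid vector $X$ satisfy a minimal relation $\sum c_j\theta_j=0$. It has at least three terms, since two terms would give duplicates by Lemma 10(a). Conjugating gives $\sum\bar c_j/\theta_j(X)=0$, a nontrivial algebraic condition on $X$. By (R), some rigid vector therefore has exactly $d$ active coordinates. Call this set $I_0$.

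Consider the torus $\{X:|\theta_i(X)|=1,\ i\in I_0\}$. Let $A'$ be the subset where all other $|\theta_k|<1$, and let $A''$ be the subset where some $|\theta_k|>1$. These sets are open and their union is dense. The first is nonempty by the choice of $I_0$, and the second by Lemma 10(c).

Some coordinate circle meets both sets. Otherwise $\overline{A'}$ would be invariant under all rotations and would be the whole torus. Say this circle is in the direction $l$, and put $I=I_0\setminus\{l\}$.

For an open set of $m=(m_i)_{i\in I}$, the surface $M$ of Section 6 therefore has points near $z$ at which $z_l$ is a side ending in a corner. By Lemma 12(a), there is a $k$ such that $(u,z_l,z_k)$ maps $M$ into a copy of $\mathcal K$. One $k$ works for a non-meagre set of $m$.

Write $z_k=g(z_I,z_l)$ near $z$. For those $m$, the function $g(m(\lambda),z_l)$ is Möbius in $\lambda$. By Lemma 13(b), $g$ depends on only one $z_i$ with $i\in I$. So $(z_i,z_l,z_k)$ maps all of $V$ into a copy of $\mathcal K$.

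For each of those $m$, the sections tangent to the persisting corner project onto an open set of lines in one of the two models of (K2). Now (B) gives a wall.

### Step 2. Moving the wall

Let $\Gamma$ be the cone generated by all $p$ for which $\Phi_p\circ\zeta$ is a coordinate. By (1), it is the cone over a polygon, and $\zeta(V)\subset\Omega_\Gamma$. Represent each facet of $\Gamma$ by an inward normal $\delta\in\mathbb R^3$. A wall curve meets $\{\delta\cdot\zeta=0\}$ at one real parameter $\lambda_\delta$.

Let $\omega$ be a coordinate independent of $\zeta$. Consider all coordinates of the form
$$z_k=\frac{\beta_k(\omega)\cdot\zeta}{\alpha_k(\omega)\cdot\zeta}\tag{7}$$
that are real and of bidegree $(1,0)$ or $(1,1)$, in lowest terms. Put $p_k(\omega)=\alpha_k\times\beta_k\not\equiv0$. Call a compact interval $J\subset\mathbb R$ *good for $\omega$* if each polynomial $\delta\cdot p_k$ is either identically zero or has no zero in $J$. All but finitely many real points are interior to a good interval.

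**Claim.** *There are a wall with the same $\zeta$ and an interval $J$ good for $\omega=\omega_1$, such that on every curve of the wall $\omega(\lambda_\delta)\in J$ for all $\delta$.*

Start with any wall. Fix the components of a wall curve other than $\omega_1$. This defines a surface $M$ as in Section 6, with $I$ consisting of two pencils and $\omega_2,\dots,\omega_{d-2}$. Varying the $\omega_1$-component gives many sections through a point, so Lemma 12 applies.

Take a generic value of $u$, normalized to be $0$. Let $\Sigma$ be an irreducible component of that fibre meeting $M^\circ$. On $\Sigma\cap M^\circ$ we have $\kappa\equiv\kappa_0>0$. So at each point some side satisfies $\kappa_l\ge\kappa_0/N$.

Take two well-separated points on that side of $B_z$. Their difference $Y$ is tangent to $\Sigma$ and has $\|Y\|\le2$. Hence
$$\|Y\|\le C|\theta_l(Y)|,\tag{8}$$
with $C$ depending only on $\kappa_0$ and $N$.

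By Lemma 12(c), all sides are Möbius functions on $\Sigma$ of one of them, say $s$. Let $\Delta$ be the set of values of $s$ for which they all lie in $\mathbb D$. By (8) and the completeness of $V$, paths in $\Delta$ lift to $\Sigma$. So $s(\Sigma)$ is a full component of $\Delta$.

Let $s$ tend to a generic boundary point of this component, along points of $\Sigma\cap M^\circ$ with the same $l$. Then $\|Y\|/|ds(Y)|\to\infty$. By (8), $z_l$ tends to a point $\tau\in\mathbb T$. By genericity, $\tau$ is interior to an interval $J$ good for $z_l$.

The sections tangent to this side have
$$z_l=\frac{a+e^{i\phi}\lambda}{1+\bar ae^{i\phi}\lambda},\qquad a\to\tau,$$
where $\phi$ ranges over a set of measure at least $\kappa_0/N$. This expression is close to $\tau$ unless $e^{i\phi}\lambda$ is close to $-\tau$. So eventually we can choose $\phi$ such that every $\lambda_\delta$ is mapped into the interior of $J$ and no other vertical coordinate is active. All nearby automorphisms then give sections with the same properties.

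This works for an open set of the components that we fixed. We may take $J$ from a countable family. So (B), with $\omega_1=z_l$, proves the claim.

### Step 3. Every coordinate (7) satisfies $p_k(J)\subset\Gamma$

By Lemma 13(b), on the lift of a generic wall curve the only coordinates that are automorphisms are the $\omega_j$ and the pencils. Let $X$ be the unit tangent to this lift at its base point. Fix a facet $\delta$, spanned by extreme rays $v,v'$.

In the coordinates (2), the $\zeta$-part of $X$ has $X_1=0$. Perturb it so that $-X_0/X_1$ lies far out on the perpendicular bisector of $[\hat v,\hat v']$, on the side of the polygon. The farthest points of the polygon are then $\hat v$ and $\hat v'$. Rescale this part to have length one, and keep the $\omega_j$-parts of $X$.

We obtain rigid unit vectors $X^\epsilon\to X$. On their discs, $x=\Phi_v$, $y=\Phi_{v'}$ and $\omega$ are automorphisms.

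Write $x$ and $y$ with denominator $\delta\cdot\zeta$, so that $\zeta=[1:x:y]$ in new real coordinates. The wall curve is $y=a_0x+b_0$. The perturbed discs are
$$y=\frac{a_\epsilon x+b_\epsilon}{1+c_\epsilon x},\qquad c_\epsilon\to0 .$$
Here $c_\epsilon\ne0$, because the two maps agree at an interior point and have different derivatives there.

Evaluate at $x=i/|c_\epsilon|$. Along a subsequence, $\zeta$ tends to a non-real point $\zeta^*=[0:1:a_0/(1\pm i)]$, and $\omega$ tends to $\omega(\lambda_\delta)\in J$. Since $\zeta^*\in\overline{\Omega_\Gamma}$ and $\delta\cdot\zeta^*=0$, the vector $\operatorname{Re}\zeta^*\times\operatorname{Im}\zeta^*$ is a positive multiple of $\delta$.

Passing to the limit in $\operatorname{Im}z_k>0$ and using (1), we get $\delta\cdot p_k(\omega(\lambda_\delta))\ge0$. As $J$ is good, this yields
$$\delta\cdot p_k\equiv0\quad\text{or}\quad\delta\cdot p_k>0\text{ on }J,\qquad\text{for all }\delta,k.\tag{9}$$

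### Step 4. The contradiction

Change $\omega$ affinely so that $[-1,1]\subset J$. Let $v_1,v_2,v_3$ be consecutive extreme rays of $\Gamma$, normalized as in Section 4, and call their coordinates $z_1,z_2,z_3$. By Lemma 8, the polynomial extension property and Montel's theorem, there is a Pick function $F$ on $\mathbb H^N$ that equals $f(\zeta,\omega)=P/Q$ on $V$. Put $h_k=\partial_kF|_V$.

On each wall curve, $f$ is a real rational function of degree two. By Lemmas 6(a) and 13(a), the functions $Q^2h_kz_k^a$, $a=0,1,2$, are real polynomials of bidegree $(2,2)$ in $(\zeta,\omega)$. Also, $Q^2h_k\ge0$ at the real points of wall curves.

Suppose $h_k\not\equiv0$. Then $z_k=P_k/Q_k$ is rational, and in lowest terms $Q^2h_k=R_kQ_k^2$ for a polynomial $R_k$. So there are three possibilities:

- $z_k=\omega$.
- $z_k$ is a pencil, and $R_k(\omega)$ is a polynomial of degree at most two that is nonnegative on $\mathbb R$.
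- $z_k$ has bidegree $(1,1)$, and $R_k$ is a positive constant.

The chain rule in $\zeta$, with (1) and (4), gives
$$(1+\omega)^2v_1+(1-\omega)^2v_2+4\omega^2v_3=\sum_kR_k(\omega)\,p_k(\omega),$$
summed over the coordinates of the last two kinds. For $\omega\in J$, every term lies in $\Gamma$, by (9). At $\omega=0$ every term must therefore lie in the facet spanned by $v_1,v_2$. At $\omega=-1$ every term must lie in the facet spanned by $v_2,v_3$.

A nonzero nonnegative quadratic cannot vanish at both points. So each pencil that occurs has $p_k$ in one of these two facets.

For a term of bidegree $(1,1)$, (9) gives $p_k=s_k(\omega)v_2$ with $s_k>0$ on $J$. But at $\omega=1$ the $v_2$-component of the sum is zero, and no term has a negative $v_2$-component. So there are no such terms.

Thus $h_k\equiv0$ except for $\omega$ and for pencils with $p_k$ in the cone spanned by $v_1,v_2,v_3$. By Theorem 2, these pencils are restrictions of Pick functions $G_k(z_1,z_2,z_3)$ on $\mathbb H^3$. In $F$, substitute $G_k$ for each of these coordinates, keep $\omega$, and substitute $i$ for all the others. This gives a Pick function $F_0$ on $\mathbb H^4$.

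By Lemma 6(b), $F_0=f$ along the wall curves. Their projections cover an open subset of $\mathcal K\times\mathbb H$, so $F_0$ extends $f$. This contradicts Proposition 7 and completes the proof of Theorem 1. ∎

**Remark** (not used above). Section 8 does not reduce to the case of products. The algebraic set
$$W=\{(x,y,z,xy,xz,yz,xyz)\}\cap\mathbb H^7$$
appears to be missing from the list in [KM3].

Logarithms identify $W$ with the convex tube $\{\operatorname{Re}w_j>0,\ w_1+\dots+w_4=1\}$, and its coordinates with the partial sums $w_I$ up to complementation. By [Za], for each complex geodesic of the tube there are real trigonometric polynomials $t_1,\dots,t_4$ of degree at most one, not all equal, such that $\operatorname{Re}w_j=0$ almost everywhere on $\{t_j<\max_kt_k\}$. Group equal $t_j$ together. The sets where the groups are maximal form a non-crossing partition of the circle, so one of them is an arc. The corresponding $w_I$ maps the geodesic conformally onto a strip. Hence $W$ is a Carathéodory set.

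At the barycentre, the norm is proportional to $\max(\sqrt2|X_j|,|X_j+X_k|)$, $j\ne k$. All seven functionals are needed, and no six are coplanar. So $W$ is not a graph over a product of discs and surfaces.
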